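\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\del}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\se}{\mathsf e}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Soliton resolution up to twice the ground state]{Soliton resolution of radial solutions up to twice the ground state for the nonlinear Schr\"odinger equation with nearly critical power}
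\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{global dynamics, soliton resolution, nonlinear Schr\"odinger equation, Liouville theorem}

\begin{abstract}
We study the focusing nonlinear Schr\"odinger equation on $\R^3$ with a pure power $p<5$. Let $\delta>0$ and let $p$ be close enough to $5$. We prove that a bounded radial solution either scatters or resolves in $\dot H^1$ into one ground state and a free wave, provided that the squared critical norm of its non-dispersive part stays below $2-\delta$ times that of the ground state. The mass, the energy and the radiation may be arbitrarily large, and no spectral assumption is made. The number $2$ is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
This paper concerns the long time behavior of radial solutions of
\begin{equation}\tag{NLS}\label{NLS}
i\del_tu+\Delta u+|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R^3,
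\end{equation}
where $7/3<p<5$. The Cauchy problem is locally well-posed in $H^1$ (see \cite{Caz03}), and the flow preserves
\[
M(u):=\|u\|_{L^2}^2,\qquad E(u):=\frac12\|\nabla u\|_{L^2}^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}.
\]
The scale invariant norm is $\|u\|_{\dot H^s}=\||\nabla|^su\|_{L^2}$, where $s:=\frac32-\frac2{p-1}$. For $\omega>0$, the ground state $Q_\omega$ is the unique positive radial $H^1$ solution of $-\Delta\varphi+\omega\varphi=\varphi^p$ (see \cite{Kwo89}). We put $Q:=Q_1$, $S_\omega:=E+\frac\omega2M$, and $K(\varphi):=\|\nabla\varphi\|_{L^2}^2-\frac{3(p-1)}{2(p+1)}\|\varphi\|_{L^{p+1}}^{p+1}$. The method of Kenig and Merle \cite{KM06} led to the following result of Holmer and Roudenko \cite{HR08}, Fang, Xie, and Cazenave \cite{FXC11}, and Akahori and Nawa \cite{AN13}.

\begin{theorem}\label{known}
Let $u_0\in H^1$ be radial and $S_\omega(u_0)<S_\omega(Q_\omega)$. The solution with data $u_0$ scatters if $K(u_0)\ge0$, and blows up in finite time if $K(u_0)<0$.
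\end{theorem}

Inui \cite{Inu16} raised the threshold in this dichotomy for solutions that are invariant under a subgroup $G$ of $\R/2\pi\mathbb Z\times O(d)$. For odd solutions on the line he reached twice the action of the ground state. The gain comes from the absence of $Q_\omega$ in the symmetry class. If $Q_\omega$ is invariant, as in the radial class, there is no gain. The question is then whether the ground state is the only other possible asymptotic state. This is the first case of the soliton resolution conjecture.

The known answers are local in nature. The threshold level was classified in \cite{DR10,CFR22}. Nakanishi and Schlag \cite{NS12} classified the radial solutions of the cubic equation whose mass-energy exceeds the threshold by a small amount, and Nakanishi and Roy \cite{NR16} treated $p=5$ in the same regime. Further above the threshold, there are sufficient conditions for scattering and for blow-up \cite{DR15}. There are also decompositions of bounded solutions into a free wave and a localized part, due to Tao \cite{Tao04,Tao07} (see also \cite{LS,Jia26}), but they do not identify the localized part. Resolution theorems for large data are known for the radial energy-critical wave equation \cite{DKM13} and for the equivariant self-dual Chern--Simons--Schr\"odinger equation \cite{KKO22}. The solitons of those equations are static. For \eqref{NLS} they oscillate, and one has to distinguish them from all other localized oscillations.

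\subsection{Main Result}
We identify the localized part up to twice the size of the ground state when $p$ is close to $5$. If $p>4$ and a radial solution is bounded in $H^1$ on $[0,\infty)$, then $e^{-it\Delta}u(t)$ has a weak limit $u_+$ in $H^1$ as $t\to\infty$ (Lemma \ref{compact}).

\begin{theorem}\label{main}
For every $\delta\in(0,1)$ there is $p_\delta\in(4,5)$ such that the following holds for $p_\delta<p<5$. Let $u$ be a radial solution of \eqref{NLS} which is bounded in $H^1$ on $[0,\infty)$ and satisfies
\begin{equation}\label{hyp}
\limsup_{t\to\infty}\|u(t)-e^{it\Delta}u_+\|_{\dot H^s}^2\le(2-\delta)\|Q\|_{\dot H^s}^2.
\end{equation}
Then one of the following occurs as $t\to\infty$.
\begin{enumerate}
\item $\|u(t)-e^{it\Delta}u_+\|_{H^1}\to0$.
\item There are $\omega>0$ and a real function $\theta$ such that
\[
\|u(t)-e^{i\theta(t)}Q_\omega-e^{it\Delta}u_+\|_{\dot H^\sigma}\to0\qquad\text{for all }0<\sigma\le1.
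\]
\end{enumerate}
\end{theorem}

We call a radial solution $u\in C(\R;H^1)\cap L^\infty(\R;H^1)$ \emph{non-radiative} if $e^{-it\Delta}u(t)\rightharpoonup0$ both as $t\to\infty$ and as $t\to-\infty$. Theorem \ref{main} follows from a Liouville theorem.

\begin{theorem}\label{liouville}
For every $\delta\in(0,1)$ there is $p_\delta\in(4,5)$ such that, for $p_\delta<p<5$, every nonzero non-radiative solution with
$\sup_t\|u(t)\|_{\dot H^s}^2\le(2-\delta)\|Q\|_{\dot H^s}^2$
is of the form $e^{i(\omega t+\theta)}Q_\omega$.
\end{theorem}

To our knowledge, these are the first results of this type for a non-integrable pure power NLS that go beyond a small neighborhood of the ground state level. Some consequences are given in Appendix \ref{appB}.

\begin{remark}\
\begin{enumerate}
\item The condition \eqref{hyp} does not restrict $M(u)$, $E(u)$, or $u_+$. It does not require $u$ to come close to a ground state at any time.
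\item Both theorems fail if $2-\delta$ is replaced by $2+\delta$, because of an excited state. See Appendix \ref{appB}.
\item The exponent $p_\delta$ comes from a compactness argument, and we say nothing about $p=3$. The assumption \eqref{hyp} is a bound along the flow, not a condition on the data. As in \cite{Tao04}, we do not prove convergence in $L^2$ in case (2).
\end{enumerate}
\end{remark}

\subsection{Idea of proof}
Put $\eps:=5-p$, $\alpha:=s-\frac12=\frac{p-3}{p-1}$, and $v:=ru$, where $r=|x|$. Then
\begin{equation}\label{eq}
iv_t+v_{rr}+Vv=0,\qquad V:=|v/r|^{p-1},\qquad r>0,
\end{equation}
and the scaling is $v\mapsto\rho^{-\alpha}v(\rho^2t,\rho r)$. We study non-radiative solutions as $\eps\to0$, in three steps.

First, we show that $|v_t|\lesssim\sqrt\eps\,r^{\alpha-2}$. The main tool is a virial identity of third order for $p=5$. Its time derivative controls $\int|v_t|^2$ even for large solutions, as the usual virial identity does for the wave equation. It follows that the solution contains at each time one copy of $W=(1+|x|^2/3)^{-1/2}$, at some scale $\la(t)$.

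Second, we look at the much larger scale $\la(t)/\eps$. There $v/\sqrt\eps$ converges to a solution $U$ of the free equation on the half-line with the nonlinear boundary condition
\[
\overline U\,U_r=-\sqrt3\pi/32\qquad\text{at }r=0.
\]
Since $U$ does not radiate, it is holomorphic in the upper half of the complex $t$-plane. The boundary condition continues both traces meromorphically to $\C$. But one trace is a half derivative of the other, and a half derivative turns a pole into a branch point. Hence there are no poles, and $U$ is a standing wave.

Third, we normalize the deviation of $v$ from a standing wave. Its limit solves a linearized problem which has only trivial solutions. So the deviation is zero for small $\eps$.

Several ideas come from earlier work. The reduction to a nonlinear and then a linear Liouville theorem is the strategy of Martel and Merle \cite{MM00}. The gain of regularity from incoming and outgoing waves follows Tao \cite{Tao04}. The time spectrum of limit trajectories was used for point nonlinearities by Komech and Komech \cite{KK07} and Kopylova \cite{Kop16}; there the spectrum is compact, which is not the case here. Our boundary condition is a time dependent form of the Pohozaev balance in \cite{AP87,BP89}. Weighted estimates are proved by blow-up, in the manner of \cite{Sim97}.

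Section \ref{sec2} treats the quintic equation. Section \ref{sec3} contains the linear theory of non-radiative functions. Theorems \ref{liouville} and \ref{main} are proved in Sections \ref{sec4} and \ref{sec5}. Appendix \ref{appA} contains three elementary lemmas.

Throughout, $j:=\im(\bar vv_r)$, so that
\begin{equation}\label{mass}
j_r=-\re(\bar vv_t).
\end{equation}
We write $\cL_vw:=iw_t+w_{rr}+\cV_vw$, where $\cV_v$ is the real differential of $v\mapsto Vv$. Thus $|\cV_vw|\le pV|w|$.

\section{Virial Argument and Rigidity for the Quintic Equation}\label{sec2}

In this section $p=5$. The functions
\[
Y_\beta(r):=\beta r(1+|\beta|^4r^2/3)^{-1/2},\qquad\beta\in\C,
\]
are stationary solutions of \eqref{eq}. We put $Y:=Y_1=rW$ and
\[
\se:=\int_0^\infty Y_r^2\,dr=\int_0^\infty\frac{Y^6}{r^4}\,dr=\frac{\|\nabla W\|_{L^2}^2}{4\pi}=\frac{3\sqrt3\pi}{16}.
\]
Note that $2\se<8/3$ and $\max Y^2/r=\sqrt3/2$.

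\begin{lemma}\label{point}
Let $0\le m\le8/3$, and let $J$ be a real function with $|J_r|\le\sqrt{mr}\,X$. Then
\[
X^2+4mr^{-2}JJ_r\ge\tfrac14X^2+4(r^{-2}J^2)_r.
\]
\end{lemma}

\begin{proof}
The difference of the two sides is $\frac34X^2+4(m-2)r^{-2}JJ_r+8r^{-3}J^2$. It is nonnegative because $16m(m-2)^2\le512/27<24$ on $[0,8/3]$.
\end{proof}

For a real function $\chi$, let $\psi:=r\chi$, $\cA:=\psi\del_r+\frac12\psi'$, and
\[
\cF_\chi:=-\frac12\re\int_0^\infty\bar v_t\,\cA v\,dr-\frac13\int_0^\infty\psi Vj\,dr.
\]

\begin{lemma}\label{identity}
Let $v$ solve \eqref{eq} with $\del_r^kv$ continuous for $k\le3$, and let $\chi\in C_c^\infty(0,\infty)$. With $q:=\im(\bar vv_t)$, we have
\begin{align*}
\cF_\chi'={}&\int\chi\,(|v_t|^2-rV_tj)\,dr+\int r\chi'\big(|v_t|^2-\tfrac23Vq\big)\,dr\\
&+\im\int v_t\big(\tfrac14\psi'''\bar v+\psi''\bar v_r\big)\,dr.
\end{align*}
If $|v|^2\le8r/3$, the first integral is at least $\int(\frac14\chi|v_t|^2-4\chi'r^{-2}j^2)\,dr$.
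\end{lemma}

\begin{proof}
Let $H:=\del_r^2+V$. Then $v_t=iHv$, $v_{tt}=iHv_t+iV_tv$, the operator $\cA$ is antisymmetric, and $[H,\cA]=2\psi'\del_r^2+2\psi''\del_r+\frac12\psi'''-\psi V_r$. Therefore
\begin{align*}
\frac d{dt}\re\int\bar v_t\cA v&=\re\int iv_t\,\overline{[H,\cA]v}+\int\psi V_tj\\
&=\int-2\psi'|v_t|^2+\big(2\psi'V+\psi V_r-\tfrac12\psi'''\big)q-2\psi''\im(v_t\bar v_r)+\psi V_tj.
\end{align*}
The identity $|v|^2(j_t-q_r)=(|v|^2)_tj-(|v|^2)_rq$ gives $Vj_t=Vq_r+\frac12V_tj-(\frac12V_r+2V/r)q$. Hence
\[
\frac d{dt}\int\psi Vj=\int\tfrac32\psi V_tj-\big(\psi'V+\tfrac32\psi V_r+2\psi V/r\big)q.
\]
These two formulas give the identity. By \eqref{mass}, $-rV_tj=4mr^{-2}jj_r$ and $|j_r|\le\sqrt{mr}\,|v_t|$, where $m=|v|^2/r$. So Lemma \ref{point} gives the last statement.
\end{proof}

In the next proposition, $u=v/r$ is allowed to be unbounded near the origin. This is needed because we apply it to limits of solutions.

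\begin{proposition}\label{quintic}
Let $v$ solve \eqref{eq} on $\R\times(0,\infty)$. Assume that $\del_r^kv$ is continuous and $|\del_r^kv|\lesssim r^{1/2-k}$ for $k\le3$, that $\int_0^\infty|v_r|^2dr\le8/3$, and that $|v_t|\lesssim r^{-1/4}$. Then $v=Y_\beta$ for a constant $\beta\in\C$.
\end{proposition}

\begin{proof}
We have $|v|^2\le8r/3$, and $\int rV\,dr\lesssim1$ by Hardy's inequality. By Lemma \ref{ode} (2), $\beta(t):=v_r(t,0+)$ exists, and
\begin{equation}\label{shoot}
|v-Y_{\beta(t)}|+r|\del_r(v-Y_{\beta(t)})|\lesssim r^{7/4}.
\end{equation}
The same lemma shows that $v=Y_\beta$ if $v_t=0$. So it suffices to prove $v_t=0$.

Let $\chi_R(r):=\chi_1(r/R)$, where $\chi_1$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\cE_R:=\int_R^{2R}\Big\{|v_t|^2+|v_t|\Big(\frac{|v|}{r^2}+\frac{|v_r|}r\Big)+\frac{j^2}{r^3}\Big\}dr.
\]
By \eqref{mass}, $|j|\le\int_0^r|v||v_t|$. In particular $\cF_{\chi_R}$ is well defined and continuous. We claim that, for $t_1<t_2$,
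\begin{equation}\label{mono}
\cF_{\chi_R}(t_2)-\cF_{\chi_R}(t_1)\ge\int_{t_1}^{t_2}\Big(\frac14\int\chi_R|v_t|^2dr-C\cE_R\Big)dt.
\end{equation}
We use Lemma \ref{identity} with $\chi=\chi_R-\chi_\rho$ and small $\rho$.

Suppose first that $\beta$ is bounded on $[t_1,t_2]$. Then $|v|\lesssim r$ near $r=0$. All the errors supported in $[\rho,2\rho]$ tend to zero as $\rho\to0$, except possibly the last integral in the identity. By \eqref{shoot}, its part over $[\rho,2\rho]$ equals $\im(\bar\beta_\rho G')+O(\rho^{1/2})$, where
\[
\beta_\rho(t):=\frac{v(t,\rho)}\rho,\qquad G(t):=\int_\rho^{2\rho}v\,\big(\tfrac14r\psi'''+\psi''\big)dr.
\]
Since $\int_\rho^{2\rho}r(\frac14r\psi'''+\psi'')dr=0$, \eqref{shoot} gives $G=O(\rho^{7/4})$. Also $\beta_\rho'=O(\rho^{-5/4})$. Integrating by parts in time, we see that this error is $O(\rho^{1/2})$. So \eqref{mono} holds in this case.

Next, let $\beta$ be unbounded in every neighborhood of $t_0$. Since $|Y_\beta|\le\sqrt3/|\beta|$, \eqref{shoot} gives $|v(t_0,r)|\lesssim r^{7/4}$. Hence $|v(t,2\rho)|\lesssim\rho^{7/4}$ for $|t-t_0|\le\rho^2$. The function $|Y_\beta|$ is nondecreasing in $r$, and $r|Y_\beta'|\le|Y_\beta|$. Using \eqref{shoot} again, we get $|v|+r|v_r|\lesssim\rho^{7/4}$ for these $t$ and $r\le2\rho$. Thus $\cF_{\chi_\rho}=O(\rho^{5/2})$ and $\cE_\rho+\int_0^{2\rho}|v_t|^2=O(\rho^{1/2})$. So \eqref{mono} holds on $[t_0,t_0+\rho^2]$ up to an error $O(\rho^{5/2})$.

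The difference of the two sides of \eqref{mono} is therefore a continuous function of $t_2$ whose lower right Dini derivative is nonnegative everywhere. This proves \eqref{mono}.

Let $I(R):=\int_{-R^2}^{R^2}\int_0^R|v_t|^2\,drdt$. We have $|\cF_{\chi_R}|\lesssim R\|v_t\|_{L^2(0,2R)}$. Choosing $-t_1,t_2\in[R^2,4R^2]$ by the mean value theorem, we obtain
\begin{equation}\label{IR}
I(R)\lesssim\big(I(2R)-I(R)\big)^{1/2}+\int_{-4R^2}^{4R^2}\cE_R\,dt.
\end{equation}
Since $\cE_R\lesssim R^{-2}$, this gives $1+I(R)\le C(1+I(2R))^{1/2}$. As $I$ grows at most polynomially, iteration shows that $I$ is bounded. So $v_t\in L^2(\R\times(0,\infty))$. Moreover, $r^{-3}j^2\lesssim(r^{-1}\int_0^r|v_t|)^2$ is integrable by Hardy's inequality. The right side of \eqref{IR} now tends to zero as $R\to\infty$, and so $v_t=0$.
\end{proof}

\begin{lemma}\label{linear}
Let $\cL_Yw=0$ on $\R\times(0,\infty)$. Assume that $w$ is bounded, that $|\del_r^kw|\lesssim r^{-1/8-k}$ for $k\le3$, and that $w(\cdot,r)\to0$ in $\mathcal D'(\R)$ as $r\to0$. Then $w=0$.
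\end{lemma}

\begin{proof}
After mollifying in time, $w=f+ig$ is smooth up to $r=0$ with bounded derivatives, and it vanishes there. Let $V=W^4$, $H=\del_r^2+V$, $Z=2V+rV_r$, and $\cA=r\del_r+\frac12$. Then $f_t=-Hg$ and $g_t=(H+4V)f$. Also $[H,\cA]=2H-Z$ and $[H+4V,\cA]=2(H+4V)-5Z$. It follows that
\[
\frac d{dt}\re\int\bar w_t\cA w=\int-2|w_t|^2+g_t(5Zf+4V\cA f)+f_t(4V\cA g-Zg).
\]
Put
\[
\mathcal G:=-\frac12\re\int\bar w_t\cA w+\frac12\int g(5Zf+4V\cA f),\qquad J:=Yg_r-Y_rg.
\]
We have $J_r=-Yf_t$ and $4V\cA g+4\cA(Vg)-6Zg=8rVJ/Y$. Hence, with $m=Y^2/r$, Lemma \ref{point} gives
\[
\mathcal G'=\int|w_t|^2+4mr^{-2}JJ_r\ge\frac14\int|w_t|^2.
\]
Since $\mathcal G$ is bounded, $\|w_t\|_{L^2}\to0$ along sequences $t_k^\pm\to\pm\infty$. Along subsequences, $w(t_k^\pm)$ converges locally in $C^1$ to a stationary solution vanishing at $0$ and at $\infty$. The stationary solutions vanishing at $0$ are the real linear combinations of $iY$ and $rY_r-Y/2$, and only the zero combination decays. Thus $\mathcal G(t_k^\pm)\to0$ by dominated convergence. So $w_t=0$, and then $w=0$.
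\end{proof}

\section{Preliminaries for the Proof of the Liouville Theorem}\label{sec3}

From now on $p>4$. Let $\mathcal S_0$ be the set of functions $\phi$ on $\R$ with $\hat\phi\in C_c^\infty(\R\setminus\{0\})$. We write $\Phi:=e^{it\del_r^2}\phi$. The first lemma adapts results of \cite{Tao04}. Its constants may depend on $p$ and $u$.

\begin{lemma}\label{compact}
Let $4<p<5$.
\begin{enumerate}
\item Let $u$ be a radial solution bounded in $H^1$ on $[0,\infty)$. Then $u_+$ exists. Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n+t)-e^{i(t_n+t)\Delta}u_+\to u_*(t)$ in $\dot H^1$ for all $t$, where $u_*$ is a non-radiative solution.
\item Every non-radiative solution is bounded in $H^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $v$ and $F:=Vv$ as odd functions on $\R$. This identifies the radial $H^\sigma(\R^3)$ norms with the $H^\sigma(\R)$ norms. Suppose that $u$ is bounded in $H^\sigma$, where $1\le\sigma\le4$. We have $\|F\|_{H^\sigma}\lesssim\|u\|_{L^\infty}^{p-1}\|u\|_{H^\sigma}$ and $|u|\lesssim1/r$. By the Strichartz estimates, $u$ is bounded in $L^m_tL^\infty_x$ on unit time intervals for $p-1<m<4$. Hence, for some $\gamma\in(0,1)$ independent of $\sigma$,
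\begin{equation}\label{Fbounds}
\|F\|_{L^1(I;H^\sigma)}\lesssim|I|^\gamma\quad(|I|\le4),\qquad\|(1-\chi_R(|r|))F\|_{H^\sigma}\lesssim R^{-3}\quad(R\ge1).
\end{equation}
Since $F$ is also bounded in $H^{-1}$, we get $|\jb{F(t'),\Phi(t)}|\lesssim\jb t^{-3}$ for $\phi\in\mathcal S_0$, uniformly in $t'$. By Duhamel's formula, $u_+$ exists. We put $v_+:=ru_+$.

Along a subsequence, $u(t_n+t)$ converges weakly for all $t$ to a solution $u_*\in L^\infty(\R;H^1)$. It is continuous in $H^1$ by the uniqueness of such solutions \cite{Caz03}. For $T>0$, the same estimate gives
\[
\jb{v(t_n+T),\Phi(T)}=\jb{v_+,\Phi(-t_n)}+O(\jb T^{-2}).
\]
For $T<0$ this holds with $v(0)$ in place of $v_+$. Letting $n\to\infty$, we see that $u_*$ is non-radiative.

Let $P_N^\pm$ be the Littlewood--Paley projections to frequencies in $\pm[N/2,2N]$, and let $\xi(t):=v(t)-e^{it\del_r^2}v_+$. Then
\begin{align*}
P_N^+\xi(t)&=-i\int_0^\infty e^{-i\tau\del_r^2}P_N^+F(t+\tau)\,d\tau,\\
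P_N^-\xi(t)&=e^{it\del_r^2}P_N^-\xi(0)+i\int_0^te^{i\tau\del_r^2}P_N^-F(t-\tau)\,d\tau.
\end{align*}
Both propagators move to the left with speed at least $N$. By non-stationary phase, their norm from $L^2(|r|<(R+N\tau)/2)$ to $L^2(r>R)$ is $O(\jb{NR+N^2\tau}^{-10})$. By \eqref{Fbounds}, the two integrals tend to zero in $L^2(r>R)$ as $R\to\infty$, for fixed $N$ and uniformly in $t$. Taking $R=0$ and splitting at $\tau=4/N$, we see that they are $O(N^{-\sigma-\gamma})$ in $L^2(r>0)$ for $N\ge1$. The free term tends to zero in $L^2(r>0)$ as $t\to\infty$, and its high frequencies are uniformly small in $H^1$. Frequencies below $N$ contribute $O(N)$ to $\|\xi\|_{\dot H^1}$. Since $\xi$ is odd, $\{\xi(t_n+t)\}_n$ is precompact in $\dot H^1$. This proves (1).

For a non-radiative solution, the same formulas hold with $\xi=v$, with both integrals over $(0,\infty)$, and without the free term. So a bound in $H^\sigma$ implies a bound in $H^{\sigma+\gamma/2}$. Iteration gives (2).
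\end{proof}

We next prove estimates that are uniform in $p$. For functions on $\R\times(0,\infty)$, let
\[
[w]_k(t,R):=\|w(t,R\,\cdot)\|_{C^k([1,2])},\qquad\|w\|_k:=\sup_{t,R}\frac{[w]_k(t,R)}{\mu(t,R)},
\]
where $C^k$ is the H\"older space and
\[
\mu(t,r):=(1+|t|+r^2)^{5/4}r^{-2}.
\]
Note that $r^\gamma\le\mu$ for $-2\le\gamma\le1/2$. A continuous function $w$ with $\|w\|_0<\infty$ is called \emph{non-radiative} if
\[
\int_1^\infty w(t)\overline{\Phi(t)}\,dr\to0\quad\text{as }t\to\pm\infty,\quad\text{for all }\phi\in\mathcal S_0.
\]
This property is invariant under time translations and parabolic dilations. If $u$ is a non-radiative solution, then $v$ and $v_t=i(v_{rr}+Vv)$ are non-radiative functions.

\begin{lemma}\label{schauder}
Let $k\in\{\frac14,\frac34,\dots,\frac{11}4\}$. Let $w$ be non-radiative, $f:=iw_t+w_{rr}$, and $\|w\|_0+\|r^2f\|_k\le1$. Then $\|w\|_{k+1/2}\le C$ and $|\int_1^\infty w\bar\Phi\,dr|\le C_\phi\jb t^{-1/4}$.
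\end{lemma}

\begin{proof}
If $r\ge(R+|t-t_0|/R)/6$, then $\mu(t,r)\lesssim(r/R)^{1/2}\mu(t_0,R)$. After a translation and a dilation, it suffices to bound $[w]_{k+1/2}(0,1)$, given that $|w|\lesssim r^{1/2}$ and $[f]_k(t,r)\lesssim r^{-3/2}$ for $r\ge(1+|t|)/6$. Let $\chi(t,r)$ be a smooth function of $r/(1+|t|)$, equal to $0$ below $1/3$ and to $1$ above $1/2$. By the Littlewood--Paley characterization of H\"older spaces, it suffices to show
\begin{equation}\label{LP}
\Big|\int\chi w\,\bar\Phi_N\,dr\Big|_{t=0}\lesssim N^{-k-1/2},\qquad\Phi_N(t,r):=N\Phi(N^2t,N(r-r_0)),
\end{equation}
for each $\phi\in\mathcal S_0$, for $r_0\in[1,2]$, and for large $N$. We assume that $\hat\phi$ is supported in $(0,\infty)$ and use positive times. Negative frequencies are treated in the same way with negative times.

For $t\ge0$ we have $|\Phi|\lesssim\jb t^{-1/2}$, and $\Phi$ decays rapidly in $(t,r)$, with its derivatives, outside a cone $ct\le r\le Ct$. The integral in \eqref{LP} tends to zero as $t\to\infty$. Its time derivative is $-i\int\chi f\bar\Phi_N$, plus terms in which $w$ is multiplied by derivatives of $\chi$. The latter are $O((N\jb t)^{-10})$, since $\Phi_N$ moves faster than the cutoff. In the first term we may replace $\chi f$ by its projection to frequencies comparable to $N$, which is $O(N^{-k}\jb r^{-3/2-k})$. So the left side of \eqref{LP} is bounded by
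\[
N^{-k-2}+N^{-k}\int_0^\infty\jb{Nt}^{-3/2-k}\jb{N^2t}^{1/2}dt\lesssim N^{-k-1/2}.
\]
For the second estimate, we use $\Phi$ itself with a sufficiently slow cutoff and integrate from $t$ to $\infty$. The time derivative is $O(\jb t^{-1-k})$.
\end{proof}

\begin{corollary}\label{cor}
Let $k$ be as above, and let $\cV(t,r):\C\to\C$ be real linear with $[r^2\cV]_k\le B$. If $w$ is non-radiative, $\|w\|_k<\infty$, and $iw_t+w_{rr}+\cV w=g$, then
\[
\|w\|_{k+1/2}\le C_B\big(\|w\|_0+\|r^2g\|_k\big).
\]
A sequence for which the right side is bounded has a subsequence converging locally uniformly to a non-radiative function.
\end{corollary}

\begin{proof}
Apply Lemma \ref{schauder} and absorb $\|w\|_k$ by interpolation. Equicontinuity in $t$ follows from the equation. The second estimate in Lemma \ref{schauder} passes to the limit.
\end{proof}

We write $\hat w(\nu,r)$ for the Fourier transform in time, so that $e^{i\nu t}$ has spectrum $\{\nu\}$.

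\begin{lemma}\label{free}
Let $w$ be non-radiative and $iw_t+w_{rr}=0$.
\begin{enumerate}
\item The traces $h_0:=w(\cdot,0+)$ and $h_1:=w_r(\cdot,0+)$ exist in $\mathcal S'(\R)$. We have $\hat w=0$ for $\nu<0$. For $\nu>0$ we have $\hat w=e^{-r\sqrt\nu}\,\hat h_0$ and $\hat h_1=-\sqrt\nu\,\hat h_0$.
\item Let $h$ be $h_0$ or $h_1$. If $h$ vanishes on an open interval, or if $\im(\bar Ah)=0$ for a constant $A\ne0$, then $w$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Tested against a Schwartz function of $t$, both $w$ and $w_{rr}=-iw_t$ are $O(r^{-2})$ near $r=0$. Integrating twice improves this to $O(|\log r|)$, so the traces exist. Integrating $\frac d{dt}\int_1^\infty w\bar\Phi$ over $\R$ gives $\int(w_r\bar\Phi-w\bar\Phi_r)(t,1)\,dt=0$. This says that $\hat w_r\pm i\sqrt{-\nu}\,\hat w=0$ at $r=1$ for $\nu<0$, with both signs. Since $\hat w_{rr}=\nu\hat w$, we get $\hat w=0$ for $\nu<0$. For $\nu>0$, the mode $e^{r\sqrt\nu}$ is excluded by polynomial growth.

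A tempered distribution with spectrum in $[0,\infty)$ is the boundary value of a holomorphic function. So it is zero if it vanishes on an interval. If it is real, its spectrum is symmetric. In both cases of (2), $\hat w$ is therefore supported at $\nu=0$. Then $w$ is a polynomial in $(t,r)$ which is $O(r^{1/2})$ as $r\to\infty$. It is independent of $r$, and hence constant.
\end{proof}

\begin{lemma}\label{inner}
Let $w$ be non-radiative with $\|w\|_{1/4}<\infty$ and $|w|\lesssim\jb r^{-1/8}$. Assume that $\cL_{Y_\beta}w=0$, where $p=5$ and $\beta\ne0$, and that $w(\cdot,0+)=0$. Then $w=0$.
\end{lemma}

\begin{proof}
We may take $\beta=1$. Corollary \ref{cor}, applied repeatedly to $R^{1/8}w(t_0+R^2t,Rr)$, gives the bounds needed in Lemma \ref{linear}.
\end{proof}

Two identities will give the boundary conditions of limits. Let $\cL_vw=g$ and $\cL_vf=0$, where $w$ and $f$ are $C^1$ in $r$ up to $r=0$ and vanish there. Then
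\begin{align}
w-rw_r&=i\del_t\int_0^r\rho w\,d\rho+\int_0^r\rho(\cV_vw-g)\,d\rho,\label{dir}\\
\re(\bar fw_r-\bar f_rw)&=\del_t\int_0^r\im(\bar fw)\,d\rho+\int_0^r\re(\bar fg)\,d\rho.\label{wron}
\end{align}
The second uses the symmetry of $\cV_v$. By the invariances of \eqref{eq}, we may take $f=iv$ or $f=rv_r-\alpha v+2tv_t$.

\section{Proof of the Liouville Theorem}\label{sec4}

Throughout this section, $p_n\uparrow5$, and $u_n$ is a nonzero non-radiative solution with power $p_n$ such that
\begin{equation}\label{size}
\limsup_{n\to\infty}\,\sup_t\|u_n(t)\|_{\dot H^{s_n}}^2<2\|\nabla W\|_{L^2}^2.
\end{equation}
By Lemma \ref{Qsize}, it suffices to prove that $u_n$ is a ground state standing wave for large $n$. We pass to subsequences freely and often omit the index $n$. Implicit constants do not depend on $n$. For each fixed $n$, Lemma \ref{compact} shows that $v$ and $v_t$ are bounded in $C^1([0,\infty))$ and vanish at $r=0$.

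\subsection{Estimates near the origin}
Let $a:=r^{-\alpha}|v|$, so that $r^2V=a^{p-1}$. The embedding $\dot H^s(\R)\subset\dot C^\alpha$ gives $[v]_{1/4}(t,R)\lesssim R^\alpha$. Applying Lemma \ref{schauder} repeatedly to all translates and rescalings of $v$, we obtain
\begin{equation}\label{symbol}
[v]_{13/4}(t,R)\lesssim R^\alpha.
\end{equation}
In particular, Corollary \ref{cor} applies to $\cV=V$ and to $\cV=\cV_v$. Hardy's inequality gives $\int_0^\infty a^2\,dr/r\lesssim1$. Hence, for every interval $J\subset(0,\infty)$ and every $t$,
\begin{equation}\label{hardy}
\int_JrV\,dr\lesssim\sup_Ja^{p-3}\lesssim1.
\end{equation}
So Lemma \ref{ode} applies to $v_{rr}=-Vv-iv_t$ with uniform constants.

The \emph{rescaling at} $(t_n,\rho_n)$ is the solution $\rho_n^{-\alpha}v_n(t_n+\rho_n^2t,\rho_nr)$. By \eqref{symbol}, a subsequence converges locally uniformly, with three derivatives in $r$, to a solution of the quintic equation. By \eqref{size} the limit satisfies $\int|v_r|^2\le2\se<8/3$. Consider the condition
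\begin{equation}\tag{S}\label{S}
|\del_tv_n|\lesssim\eta_n(r^{\alpha-2}+r^{-1/4})\ \text{ on }\R\times(0,\infty),\qquad\eta_n\to0.
\end{equation}
Under \eqref{S}, every limit with $\rho_n\lesssim1$ is stationary, and so it is some $Y_\beta$.

\begin{lemma}\label{one}
Assume \eqref{S}. If $\rho_n,\rho_n'\lesssim1$, $a_n(t_n,\rho_n)\gtrsim1$, and $a_n(t_n,\rho_n')\gtrsim1$, then $\rho_n\sim\rho_n'$.
\end{lemma}

\begin{proof}
Both rescalings of $u_n(t_n)$ converge in $\mathcal S'(\R^3)$ to $W$, up to phase and scale. For large $L$, the frequencies in $[1/(L\rho_n),L/\rho_n]$ therefore contribute at least $\|\nabla W\|_{L^2}^2-o_L(1)$ to $\|u_n(t_n)\|_{\dot H^s}^2$ as $n\to\infty$. The same holds for $\rho_n'$. If $\rho_n/\rho_n'$ tends to $0$ or $\infty$, the two shells are disjoint. This contradicts \eqref{size}.
\end{proof}

Let $I$ be a compact interval and $\la_n\lesssim1$. The next condition says that the bubble dominates the solution on $I\times(0,1]$:
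\begin{equation}\tag{H}\label{H}
\eta_n\lesssim\la_n^\alpha,\qquad|v_n(t,r)|\lesssim\la_n^\alpha\lesssim|v_n(t,\la_n)|\qquad(t\in I,\ r\le1).
\end{equation}

\begin{lemma}\label{neck}
Assume \eqref{S} and \eqref{H}. Let $w_n=\tau_n(t)\del_tv_n-ic_nv_n$, where $c_n\in\R$ and $\tau_n$ is real, bounded, and Lipschitz. Put $g_n:=\cL_{v_n}w_n$. Assume that $\|w_n\|_0\lesssim1$, that $[g_n]_{1/4}(t,r)\lesssim r^{\alpha-2}$, and that $|g_n|\lesssim r^{-1/2}$ on $I\times(0,1]$. Then, with $d(t):=\operatorname{dist}(t,\del I)$,
\[
d(t)(r+\la_n)^{1/8}|w_n(t,r)|\lesssim1\qquad\text{on }I\times(0,1].
\]
\end{lemma}

\begin{proof}
The supremum of the left side is finite for each $n$. Suppose that it tends to infinity, and choose $(t_n,\rho_n)$ where at least half of it is attained. Put $d_n:=d(t_n)$ and $m_n:=|w_n(t_n,\rho_n)|$. Then $d_nm_n\to\infty$ and $m_n\lesssim\rho_n^{-2}$, so $d_n/\rho_n^2\to\infty$. Let
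\[
\tilde w_n(t,r):=m_n^{-1}w_n(t_n+\rho_n^2t,\rho_nr),\qquad X:=|t|+r^2.
\]
For a small $c>0$ and $X\le cd_n/\rho_n^2$, we have
\begin{equation}\label{neckbd}
|\tilde w_n|\le4\Big(\frac{\rho_n+\la_n}{\rho_nr+\la_n}\Big)^{1/8}.
\end{equation}
For larger $X$, we have $|\tilde w_n|\lesssim d_n\rho_n^{-2}(1+\rho_n^2X)^{5/4}r^{-2}\lesssim\mu$. Thus $\|\tilde w_n\|_0\lesssim1$. The rescaled source $\tilde g_n$ satisfies $\|r^2\tilde g_n\|_{1/4}\to0$, and $r^{1/2}\tilde g_n\to0$ uniformly on bounded sets. By Corollary \ref{cor}, $\tilde w_n$ converges to a non-radiative $w$ with $|w(0,1)|=1$. We show that $w=0$.

\smallskip
\noindent\textbf{Case 1:} $\rho_n\lesssim\la_n$. The bound \eqref{neckbd} is uniform in $r$. By Lemma \ref{one} and \eqref{hardy}, the rescaled potentials satisfy $\lim_{r\to0}\limsup_n\int_0^r\rho V\,d\rho=0$, locally uniformly in $t$. Passing to the limit in \eqref{dir} and letting $r\to0$, we get $w(\cdot,0+)=0$. If $\rho_n/\la_n\to0$, then $w$ solves the free equation, and $w=0$ by Lemma \ref{free}. If $\rho_n\sim\la_n$, then $\cL_{Y_\beta}w=0$ with $\beta\ne0$, and $w=0$ by Lemma \ref{inner}.

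\smallskip
\noindent\textbf{Case 2:} $\rho_n/\la_n\to\infty$. Now $w$ solves the free equation and $|w|\le4r^{-1/8}$. The functions $f_n:=\la_n^{-\alpha}v_n(t_n+\rho_n^2t,\rho_nr)$ are bounded by a fixed constant on bounded sets. Their derivatives $\del_tf_n$ and $\del_r^2f_n$ tend to zero locally uniformly. So $f_n$ converges to a constant $A$. Lemma \ref{ode} (1) gives
\[
\la_n^\alpha\lesssim|v_n(t_n,\la_n)|\lesssim|v_n(t_n,\rho_n)|+\rho_n|\del_rv_n(t_n,\rho_n)|+\eta_n\rho_n^\alpha,
\]
and hence $A\ne0$. From \eqref{wron} with $f=if_n$ we get $\im(\bar Aw_r)=-\del_t\int_0^r\re(\bar Aw)$. So $\im(\bar Ah_1)=0$. By Lemma \ref{free}, $w$ is constant, and it is zero because it decays.
\end{proof}

We can now derive the nonlinear boundary condition.

\begin{lemma}\label{bc}
Assume \eqref{S}, $\eps_n/\eta_n^2\to\kappa\in[0,\infty)$, and $|v_n(0,1)|+|\del_rv_n(0,1)|\lesssim\eta_n$. Then $v_n/\eta_n$ converges locally uniformly, with its $r$-derivative, to a solution $U$ of the free equation which is continuous up to $r=0$. Let $z:=U(\cdot,0)$. If $z(t_0)\ne0$, then the following hold for $t$ near $t_0$.
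\begin{enumerate}
\item \eqref{H} holds with $\la_n=L(\eta_n|z(t_0)|)^{1/\alpha}$, and $a_n(t,\la_n)\ge1/(2L)$. Here $L$ is an absolute constant.
\item $|\del_tv_n|\lesssim\eta_n(r+\la_n)^{-1/8}$ for $r\le1$.
\item $b:=U_r(\cdot,0)$ is continuous, and $\bar zb=-\kappa\se/6$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation at $t=0$ and \eqref{S} bound $v_n/\eta_n$ on compact sets, together with its derivatives $\del_t$, $\del_r$, $\del_r^2$. This gives $U$. Since $|U_{rr}|=|U_t|\lesssim r^{-3/2}$ near $r=0$, the function $U$ is continuous up to $r=0$, and $rU_r\to0$ there.

Let $z_0:=|z(t_0)|$, let $t$ be close to $t_0$, and let $R$ be small. By Lemma \ref{ode} (1), $|v|+r|v_r|\le C\eta z_0$ on $(0,R]$ for large $n$, with $C$ absolute. Hence $\int_\la^RrV\le CL^{3-p}$. Taylor's formula gives
\[
|v(t,\la)-v(t,R)+(R-\la)v_r(t,R)|\le CL^{-1}\eta z_0+O(\eta R^\alpha).
\]
So $|v(t,\la)|\ge\eta z_0/2$ if $L$ is large and $R$ is small. This proves (1). Lemma \ref{neck} with $w_n=\del_tv_n/\eta_n$ gives (2).

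By (2), $|U_{rr}|\lesssim r^{-1/8}$, so $U_r$ is continuous up to $r=0$. By \eqref{mass}, $|j|\lesssim\eta^2r^{7/8}$, and thus $\im(\bar zb)=0$. Multiplying \eqref{eq} by $2r\bar v_r-\bar v$ and integrating the real part, we get
\begin{equation}\label{poho}
r|v_r|^2-\re(\bar vv_r)+\frac{2rV|v|^2}{p+1}=\frac\eps{p+1}\int_0^rV|v|^2d\rho+\im\int_0^rv_t(2\rho\bar v_r-\bar v)\,d\rho.
\end{equation}
The last term is $O(\eta^2r^{7/8})$. Let $\tilde v$ be the rescaling at $(t,\la)$, taken at time $0$. It converges to some $Y_\beta\ne0$. By (2), Lemma \ref{one}, \eqref{hardy}, and Lemma \ref{ode} (2), we have $|\tilde v(\rho)|\lesssim\min\{\rho,1\}$ for $\rho\le1/\la$. Also $\la^{2\alpha-1}=\la^{-\eps/(p-1)}\to1$, because $\eps^{1/(2\alpha)}\lesssim\la\le1$. By dominated convergence,
\[
\int_0^rV|v|^2d\rho=\la^{2\alpha-1}\int_0^{r/\la}|\tilde v|^{p+1}\rho^{1-p}d\rho\to\se.
\]
Divide \eqref{poho} by $\eta^2$, let $n\to\infty$, and then let $r\to0$. This gives $-\re(\bar zb)=\kappa\se/6$.
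\end{proof}

\subsection{Smallness of the time derivative}

\begin{proposition}\label{slow}
We have $|\del_tv_n|\lesssim\sqrt{\eps_n}\,r^{\alpha-2}$ on $\R\times(0,\infty)$.
\end{proposition}

\begin{proof}
Let $\Theta_n(r):=\sup_tr^{2-\alpha}|\del_tv_n(t,r)|$. It is bounded by \eqref{symbol}, and it tends to zero as $r\to0$ for fixed $n$. If the claim fails, there is $\vartheta_n\to0$ with $\vartheta_n/\sqrt{\eps_n}\to\infty$ and $\vartheta_n<\sup\Theta_n$. The supremum of $(\Theta_n(r)-\vartheta_n)r^{\alpha-7/4}$ is finite and positive. By scaling, we assume that at least half of it is attained at $r=1$. Put $\eta_n:=\Theta_n(1)>\vartheta_n$. After a time translation,
\[
|\del_tv_n|\le\vartheta_nr^{\alpha-2}+2\eta_nr^{-1/4},\qquad|\del_tv_n(0,1)|\ge\eta_n/2.
\]
If $\eta_n\not\to0$, the limit of $v_n$ contradicts Proposition \ref{quintic}. So \eqref{S} holds, and $v_n\to Y_\beta$. By Corollary \ref{cor}, $\del_tv_n/\eta_n$ converges to a non-radiative $w$ with $w(0,1)\ne0$ and $|w|\lesssim r^{-1/4}$ for $r\ge1$. We show that $w=0$.

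Suppose that $\beta\ne0$. Then \eqref{H} holds with $\la_n=1$ on every interval of length $1$, with the same constants for large $n$. Lemma \ref{neck}, applied to diagonal sequences of time translates, shows that $w$ is bounded on $\R\times(0,1]$. As in Case 1 of that lemma, $w(\cdot,0+)=0$. So $w=0$ by Lemma \ref{inner}.

Suppose that $\beta=0$. Then $w$ solves the free equation and decays, so it suffices to check the assumption of Lemma \ref{free} (2). We apply Lemma \ref{bc} with
\[
\eta_n':=\eta_n+|v_n(0,1)|+|\del_rv_n(0,1)|\to0
\]
in place of $\eta_n$. Here $\kappa=0$, and $U_t=cw$ with $c:=\lim\eta_n/\eta_n'$.

\smallskip
\noindent\textbf{Case 1:} $c>0$. If $z\equiv0$, then $h_0=0$. Otherwise $b=0$ on an interval, and $h_1$ vanishes there.

\smallskip
\noindent\textbf{Case 2:} $c=0$. Then $U=A+Br\ne0$, and $AB=0$ by Lemma \ref{bc} (3). Fix $h>0$ and let $D_n:=(v_n(t+h)-v_n(t))/\eta_n$. It converges to $D:=\int_t^{t+h}w$. For $r\le2$ we have
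\[
|\del_r^2D_n|\lesssim\big(V(t+h)+V(t)\big)|D_n|+r^{\alpha-2}.
\]
By Lemma \ref{ode} (1), $D_n$ and $v_n/\eta_n'$ are bounded on $(0,1]$, locally uniformly in $t$. Take the difference of $j=-\frac12\del_t\int_0^r|v|^2$ at the times $t+h$ and $t$, and divide it by $\eta_n\eta_n'$. In the limit,
\[
\im(\bar UD_r-\bar U_rD)=-\del_t\int_0^r\re(\bar UD).
\]
Let $r\to0$, divide by $h$, and let $h\to0$. We get $\im(\bar Ah_1-\bar Bh_0)=0$. Exactly one of $A$ and $B$ is nonzero, so Lemma \ref{free} (2) applies.
\end{proof}

The bound in Proposition \ref{slow} is scale invariant. So \eqref{S} holds for all rescalings with $\eta_n=\sqrt{\eps_n}$, and Lemma \ref{one} holds without the restriction $\rho_n,\rho_n'\lesssim1$.

\subsection{Rigidity for the limiting point interaction}

\begin{proposition}\label{pointint}
Let $c_*>0$. Let $U$ be a non-radiative solution of the free equation with $|U_t|\lesssim r^{-3/2}$ and $|U_r|\lesssim r^{-1/2}$, and with traces $z=U(\cdot,0)$ and $b=U_r(\cdot,0)$. Assume that $z(0)\ne0$. Assume also that, locally on $\{z\ne0\}$, we have $|U_t|\lesssim r^{-1/8}$ and $\bar zb=-c_*$. Then
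\[
U=Ae^{i\omega t-\sqrt\omega\,r},\qquad|A|^2\sqrt\omega=c_*.
\]
\end{proposition}

\begin{proof}
The bounds imply $|U(t,r)-U(t',r)|\lesssim|t-t'|^{1/4}$ for all $r\ge0$. By Lemma \ref{free}, the Poisson integral extends $U(\cdot,r)$ holomorphically to $\zeta=t+iy$, $y>0$. We have $|z(\zeta)|\lesssim\jb\zeta^{1/4}$ and $|\del_\zeta U|\lesssim y^{-3/4}$. The formula $b=U_r(\cdot,r)+i\del_\zeta\int_0^rU$ extends $b$, and the choice $r=\sqrt y$ gives $|b(\zeta)|\lesssim y^{-1/4}$. Moreover,
\begin{equation}\label{half}
b(\zeta)=-\frac1{2\sqrt\pi}\int_0^\infty\big(z(\zeta)-z(\zeta+i\rho)\big)\rho^{-3/2}d\rho.
\end{equation}
Indeed, by Lemma \ref{free} the Fourier transforms of the two sides agree for $\nu\ne0$. So they differ by a polynomial, and both are $O(y^{-1/4})$.

By the boundary condition and the reflection principle, the formulas
\begin{equation}\label{reflect}
z(\zeta):=-c_*\big/\overline{b(\bar\zeta)},\qquad b(\zeta):=-c_*\big/\overline{z(\bar\zeta)}\qquad(\im\zeta<0)
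\end{equation}
continue $z$ and $b$ meromorphically across $\{t\in\R:z(t)\ne0\}$. In particular, they are smooth on this set.

We show that this set is $\R$. On it, $\bar U_t(U_r-b)=O(r^{3/4})$ and $\bar U_tb\to\bar z'b$ in distributions as $r\to0$. Since $\del_t|U_r|^2=2\del_r\re(\bar U_tU_r)$, we obtain
\[
\frac d{dt}\Big(\int_0^\infty\chi_1|U_r|^2dr-c_*\log|z|^2\Big)=-2\int_0^\infty\chi_1'\re(\bar U_tU_r)\,dr=O(1).
\]
So $z$ cannot tend to zero in finite time. Hence $z$ and $b$ are meromorphic on $\C$.

Suppose that $z$ has a pole. Let $\zeta_0$ be the highest pole on its vertical line, and let $k$ be its order. By analytic continuation, \eqref{half} holds on the open vertical ray above $\zeta_0$. As $h\downarrow0$, it gives
\[
|b(\zeta_0+ih)|\sim h^{-k-1/2}\int_0^\infty\big(1-(1+\rho)^{-k}\big)\rho^{-3/2}d\rho.
\]
This is impossible for a meromorphic function. So $z$ is entire, and so is $b$ by \eqref{half}. By \eqref{reflect} and Lemma \ref{entire}, $z=Ae^{i\omega\zeta}$ with $\omega\ge0$. Then $b=-\sqrt\omega\,z$, so $|A|^2\sqrt\omega=c_*$. Lemma \ref{free} (2), applied to $U-Ae^{i\omega t-\sqrt\omega r}$, completes the proof.
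\end{proof}

\begin{proposition}\label{profile}
For large $n$ and every $t$, there is $\la(t)>0$ with $a(t,\la(t))\ge1/2$. Put $\ell(t):=\eps^{-1/(2\alpha)}\la(t)$. Then the following hold.
\begin{enumerate}
\item $|v(t,r)|\lesssim\sqrt\eps\,(\ell(t)^\alpha+r^\alpha)$.
\item For any $t_n$, the rescaling at $(t_n,\ell(t_n))$, divided by $\sqrt\eps$, converges along a subsequence to $Ae^{i\omega t-\sqrt\omega r}$, where $|A|\sim\omega\sim1$. The convergence is locally uniform, with three derivatives in $r$.
\item There is $C_0$ such that, for every $T$ and large $n$, we have $C_0^{-1}\le\ell(t')/\ell(t)\le C_0$ whenever $|t'-t|\le T\ell(t)^2$. In particular, $\ell(t')\le C_0\ell(t)+o(1)|t'-t|^{1/2}$ for all $t,t'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $m_n:=\sup a_n\to0$. Rescale at a point where $a_n\ge m_n/2$ and divide by $m_n$. By Corollary \ref{cor}, the limit is a nonzero non-radiative free solution bounded by $r^{1/2}$. This contradicts Lemma \ref{free}. So $m_n\gtrsim1$.

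If $a_n(t_n,\rho_n)\gtrsim1$, the rescaling converges to some $Y_\beta\ne0$, so $\liminf_n\sup_ra_n(t_n,r)\ge(3/4)^{1/4}$. Hence, for large $n$, the continuous function $t\mapsto\sup_ra_n(t,r)$ exceeds $1/2$ somewhere and never equals $1/2$. This gives $\la(t)$.

By Lemma \ref{one} and \eqref{hardy}, $\int_{C\la(t)}^\infty rV\le1/2$ for a large constant $C$. So (1) follows from Lemma \ref{ode} (3).

After the rescaling in (2), we have $|v|/\sqrt\eps\lesssim1+r^\alpha+|t|r^{\alpha-2}\lesssim\mu$. Corollary \ref{cor} gives convergence to a non-radiative free solution $U$. It satisfies $|U_{rr}|=|U_t|\lesssim r^{-3/2}$ and grows sublinearly in $r$, so $|U_r|\lesssim r^{-1/2}$. Since $|v(0,\la(0))|\ge\sqrt\eps/2$, Lemma \ref{ode} (1) with small $R$ gives $|z(0)|\gtrsim1$. By (1), $|z(0)|\lesssim1$. Now Lemma \ref{bc} with $\kappa=1$ and Proposition \ref{pointint} give (2).

In this limit $|z|$ is constant. So Lemma \ref{bc} (1) and Lemma \ref{one} show that the rescaled $\ell$ is comparable to $1$ on every bounded time interval, with fixed constants. As $t_n$ is arbitrary, this is the first claim in (3). The second follows by applying the first with $t$ and $t'$ exchanged.
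\end{proof}

\subsection{Linearization and end of the proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
\textbf{Step 1: The deviation from a standing wave.}
For fixed $n$, the function $\ell$ is bounded above and below, since $|v|\le C_n\min\{r,1\}$. Define nodes by $T_0:=0$ and $T_{\pm(k+1)}:=T_{\pm k}\pm\ell(T_{\pm k})^2$ for $k\ge0$. Let $\tau$ be the function which is affine between consecutive nodes and satisfies
\[
\tau(T_k)=\re\frac{iv}{v_t}\big(T_k,\ell(T_k)\big).
\]
By Proposition \ref{profile}, $\tau$ is well defined and $\tau\sim\ell^2$. Put
\[
\mathsf w:=\tau v_t-iv,\qquad\sigma:=\sup_{t,r}\frac{|\mathsf w(t,r)|}{\sqrt\eps\,\big(\ell(t)^{\alpha+1/4}r^{-1/4}+r^\alpha\big)}<\infty.
\]
Under a rescaling, we transform $\ell$ as a length, and $\tau$ and the nodes as times. Then $\sigma$ and $\tau'$ are unchanged. We have
\begin{equation}\label{weq}
\cL_v\mathsf w=i\tau'v_t,\qquad\re(\mathsf w/v_t)\big(T_k,\ell(T_k)\big)=0.
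\end{equation}

Suppose that $\sigma=0$. Then $\tau$ is constant by \eqref{weq}, and $u=e^{it/\tau}\varphi$. By uniqueness for the radial ODE, $\varphi$ is real up to a constant phase. If it changes sign, Hardy's inequality gives a point with $r^2V\ge1/4$ in each of its first two nodal intervals. By Lemma \ref{one}, both points are comparable to $\la$. At this scale $v$ is close to some $Y_\beta\ne0$, so it cannot have opposite signs at the two points if $n$ is large. Thus $\varphi=e^{i\theta}Q_{1/\tau}$.

It remains to exclude that $\sigma_n>0$ along a subsequence. In that case $|\tau'|\lesssim\sigma$. Indeed, suppose that $|\tau'|/\sigma\to\infty$ on a sequence of intervals $(T_k,T_{k+1})$. Rescale at $(T_k,\ell(T_k))$ and divide the equation in \eqref{weq} by $\sqrt\eps\,\tau'$. The left side tends to zero in distributions, and the right side does not, by Proposition \ref{profile} (2).

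We now put $w_n:=\mathsf w/(\sigma\sqrt\eps)$ and $g_n:=\cL_vw_n$. Then
\begin{equation}\label{wbd}
|w_n|\le\ell^{\alpha+1/4}r^{-1/4}+r^\alpha,\qquad[g_n]_{1/4}\lesssim[v_t/\sqrt\eps]_{1/4}\lesssim r^{\alpha-2}.
\end{equation}
The last bound follows from Proposition \ref{slow} and Corollary \ref{cor}. Choose $(t_n,r_n)$ where $|w_n|$ is at least half of its bound in \eqref{wbd}.

\smallskip
\noindent\textbf{Step 2: We have $r_n\sim\ell(t_n)$.}
Suppose that $r_n/\ell(t_n)\to\infty$, and rescale at $(t_n,r_n)$. Then $\ell(t)\le o(1)\jb t^{1/2}$. By Proposition \ref{profile} (1) and Corollary \ref{cor}, $v/\sqrt\eps$ converges to a non-radiative free solution which is $O(r^{1/2})$. It is zero by Lemma \ref{free}, and so $g_n\to0$ in distributions. Then $w_n$ also converges to a non-radiative free solution which is $O(r^{1/2})$, and hence to zero. This contradicts $|w_n(0,1)|\ge1/2$.

So $r_n\lesssim\ell(t_n)$. From now on we rescale at $(t_n,\ell(t_n))$, so that $v/\sqrt\eps\to U=Ae^{i\omega t-\sqrt\omega r}$. By Lemma \ref{bc} and Lemma \ref{ode} (1),
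\begin{equation}\label{near}
|v|+r|v_r|\lesssim\sqrt\eps,\qquad|v_t|\lesssim\sqrt\eps\,r^{-1/8}\qquad(r\le1),
\end{equation}
locally uniformly in $t$. Since $\ell(t)\lesssim\jb t^{1/2}$, we have $\|w_n\|_0\lesssim1$. Lemma \ref{neck} gives $|w_n(0,r)|\lesssim r^{-1/8}$ for $r\le1$. As $|w_n(0,r_n)|\ge r_n^{-1/4}/2$, we get $r_n\gtrsim1$.

Thus $w_n$ converges to a non-radiative function $w\ne0$ with $|w|\lesssim r^{-1/4}+r^{1/2}$. The nodes converge to a two-sided sequence with gaps comparable to $1$. The functions $(\tau-\tau(0))/\sigma$ converge to a Lipschitz function $\varsigma$, which is affine between the limiting nodes.

\smallskip
\noindent\textbf{Step 3: An orthogonality condition.}
We claim that
\begin{equation}\label{orth}
\int_0^\infty\re(\bar Uw)(0,r)\,dr=0.
\end{equation}
We work at $t=0$. By \eqref{mass}, $\int_0^R\re(\bar v\mathsf w)\,dr=-\tau j(R)$. Also
\[
v_{rr}=(\tau^{-1}-V)v-i\tau^{-1}\mathsf w,
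\]
and $\tau^{-1}-V\sim1$ on $[1,\infty)$. The homogeneous equation has a positive solution $\varphi$ on $[1,\infty)$ with $\varphi'/\varphi\le-c<0$. Integrating $(\varphi v_r-\varphi'v)_r=-i\varphi\mathsf w/\tau$ from $R$ to $\infty$, we get $|v_r-(\varphi'/\varphi)v|(R)\lesssim\sigma\sqrt\eps\,R^{1/2}$. Hence $|j(R)|\lesssim\sigma\sqrt\eps\,R^{1/2}|v(R)|$. Dividing by $\sigma\eps$ and letting $n\to\infty$ gives $|\int_0^R\re(\bar Uw)\,dr|\lesssim R^{1/2}e^{-\sqrt\omega R}$. This proves \eqref{orth}.

\smallskip
\noindent\textbf{Step 4: The linearized problem.}
The functions $y_n:=(\tau(0)v_t-iv)/(\sigma\sqrt\eps)$ satisfy $\cL_vy_n=0$. They converge to $y:=w-\varsigma U_t$, which is a non-radiative free solution. Let $h_0,h_1$ be its traces. Apply \eqref{wron} to $y_n$ with $f=iv/\sqrt\eps$ and with $f=(rv_r-\alpha v+2tv_t)/\sqrt\eps$. By \eqref{wbd} and \eqref{near}, the integrand is $O(\rho^{-3/8})$, so we can let $n\to\infty$ and then $r\to0$. Thus $\re(\bar fy_r-\bar f_ry)=0$ at $r=0$ for $f=iU$ and for $f=rU_r-U/2+2tU_t$.

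After a dilation and a multiplication by a constant, we may assume $U=e^{it-r}$. The two conditions then read $\im(e^{-it}(h_1+h_0))=0$ and $\re(e^{-it}(h_1-h_0))=0$. That is,
\begin{equation}\label{linbc}
e^{-it}h_1=\overline{e^{-it}h_0},\qquad\text{or}\qquad\hat h_1(\nu)=\overline{\hat h_0(2-\nu)}.
\end{equation}
We combine this with Lemma \ref{free} (1). For $\nu>2$ we get $\hat h_1=0$, and so $\hat h_0=0$. For $0<\nu<2$ we get $(\sqrt{\nu(2-\nu)}-1)\hat h_0=0$. So the spectrum of $y$ lies in $\{0,1,2\}$. The part of $y$ with spectrum $\{0\}$ is a polynomial which is $O(r^{1/2})$ for large $r$, and so it is a constant. Thus $\hat h_1=0$ near $0$. By \eqref{linbc}, $\hat h_0=0$ near $2$. Then $\hat h_1=0$ near $2$, and $\hat h_0=0$ near $0$.

The spectrum of $y$ is therefore contained in $\{1\}$. Since $y$ grows at most linearly in $t$,
\[
y=\big(c_0+c_1(t+ir/2)\big)e^{it-r}.
\]
By \eqref{linbc}, $c_1=im$ with $m\in\R$, and $\re c_0=-m/4$. As $y=w$ at $t=0$, \eqref{orth} becomes
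\[
0=-m\int_0^\infty\Big(\frac14+\frac r2\Big)e^{-2r}dr=-\frac m4.
\]
So $y=cU_t$ with $c\in\R$, and $w=(\varsigma+c)U_t$. By \eqref{weq}, $\varsigma+c$ vanishes at all the nodes. Since it is affine between them, $w=0$. This contradicts Step 2.
\end{proof}

\section{Proof of the Resolution Result}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\xi(t):=u(t)-e^{it\Delta}u_+$. We have $\|e^{it\Delta}u_+\|_{L^{p+1}}\to0$ and $\jb{\nabla\xi(t),\nabla e^{it\Delta}u_+}\to0$. Hence
\[
E(\xi(t))\to E_*:=E(u)-\tfrac12\|\nabla u_+\|_{L^2}^2.
\]
Let $t_n\to\infty$. By Lemma \ref{compact}, along a subsequence $\xi(t_n+t)\to u_*(t)$ in $\dot H^1$, where $u_*$ is non-radiative. Since $\xi$ is bounded in $L^2$, the convergence also holds in $L^{p+1}$ and in $\dot H^\sigma$ for $0<\sigma\le1$. So $E(u_*)=E_*$. By \eqref{hyp} and Theorem \ref{liouville}, either $u_*=0$ or $u_*(0)=e^{i\theta}Q_\omega$.

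We have $E(Q_\omega)=\omega^{1-s}E(Q)$ with $E(Q)>0$. So the number $E_*$ determines which alternative holds, and it determines $\omega$. If $E_*\ne0$, we obtain (2).

If $E_*=0$, then $\|u(t)\|_{L^{p+1}}\to0$. Let $m:=\frac{4(p+1)}{3(p-1)}\in(2,p+1)$ and $X:=\|u\|_{L^m([T,T'];W^{1,p+1})}$. The Strichartz estimates give
\[
X\lesssim1+\sup_{t\ge T}\|u(t)\|_{L^{p+1}}^{p+1-m}\,X^{m-1}.
\]
For large $T$, a continuity argument bounds $X$ uniformly in $T'$. So the Duhamel integral converges in $H^1$, and we obtain (1).
\end{proof}

\appendix

\section{Lemmas}\label{appA}

\begin{lemma}\label{ode}
Let $|y''|\le P|y|+h$ on $(0,\infty)$, where $P,h\ge0$ and $\int_0^\infty rP\,dr\le B$. The constants below depend only on $B$.
\begin{enumerate}
\item For $r\le R$, we have $|y(r)|+r|y'(r)|\lesssim|y(R)|+R|y'(R)|+\int_0^R\rho h\,d\rho$.
\item Let $y=O(r^{1/2})$ at $0$ and $h\in L^1_{\rm loc}[0,\infty)$. Then $\beta:=y'(0+)$ exists, and $|y(r)|/r+|y'(r)|\lesssim|\beta|+\int_0^rh$. If $\int_0^RrP$ is small enough, then $|\beta|\lesssim|y(R)|/R+\int_0^Rh$.
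\item Let $h=\eta r^{\alpha-2}$ with $\eta>0$ and $\frac14\le\alpha\le\frac12$. Let $y=O(r^\alpha)$ and $y'\to0$ at infinity, and let $\int_R^\infty rP\le\frac12$. Then $|y(r)|\lesssim|y(R)|+\eta r^\alpha$ for $r\ge R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both $|y(r)|$ and $r|y'(r)|$ are at most $|y(R)|+R|y'(R)|+\int_r^R\rho(P|y|+h)$. Apply Gronwall's inequality.

(2) Choose $r_0$ with $\int_0^{r_0}rP\le\frac14$, and let $m(r):=\sup_{[r,r_0]}|y'|$. Since $|y(\rho)|\le|y(r)|+\rho m(r)$ on $[r,r_0]$, we get $m(r)\le C+\frac14m(r)+|y(r)|/(4r)$, where $C$ depends on $y$. So $|y'|\le C'+|y|/(3r)$, that is, $(r^{-1/3}|y|)'\le C'r^{-1/3}$. Hence $y=O(r)$, $y''$ is integrable at $0$, and $\beta$ exists. The first bound follows from $|y'(r)-\beta|\le\int_0^r(P|y|+h)$ and Gronwall's inequality. The second follows by inserting the first into $|y(R)/R-\beta|\le\int_0^R(P|y|+h)$.

(3) We have $|y(r)|\le|y(R)|+\int_R^\infty\min\{r,\rho\}(P|y|+h)\,d\rho$. Since $\min\{r,\rho\}\rho^\alpha\le\rho r^\alpha$, the finite number $m:=\sup_{r\ge R}|y|/(|y(R)|+\eta r^\alpha)$ satisfies $m\le C+m/2$.
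\end{proof}

\begin{lemma}\label{entire}
Let $z$ and $b$ be entire functions such that $z(\zeta)\overline{b(\bar\zeta)}$ is a nonzero constant. Assume that $|z(\zeta)|\lesssim\jb\zeta$ and $|b(\zeta)|\lesssim y^{-1/4}$ for $y=\im\zeta>0$. Then $z=Ae^{i\omega\zeta}$ with $\omega\ge0$.
\end{lemma}

\begin{proof}
Neither function has zeros, so $z=e^g$ with $g$ entire. The function $\log(C|\zeta+i|/|z|)$ is positive and harmonic for $y>0$. The function $\log(Cy_0^{-1/4}/|b|)$ is positive and harmonic for $y>y_0$. Harnack's inequality and the relation between $z$ and $b$ give $|\re g|\lesssim\jb\zeta^4y^{-2}$ for all $y\ne0$. Hence $|g'|\lesssim\jb\zeta^4|y|^{-3}$. On the circle $|\zeta|=R$ we have $|\zeta^2-R^2|=2R|y|$. The maximum principle for $(\zeta^2-R^2)^3g'$ shows that $g'$ has polynomial growth. So $g$ is a polynomial. Since $\re g\le C+\log\jb\zeta$ in the upper half-plane, $g=i\omega\zeta+\text{const}$ with $\omega\ge0$.
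\end{proof}

\begin{lemma}\label{Qsize}
We have $\limsup_{p\to5}\|Q\|_{\dot H^s}^2\le\|\nabla W\|_{L^2}^2$.
\end{lemma}

\begin{proof}
The ground state minimizes the $H^1$ norm on the Nehari manifold $\{\varphi\ne0:\|\varphi\|_{H^1}^2=\|\varphi\|_{L^{p+1}}^{p+1}\}$ (see \cite{Caz03}). So, for every nonzero $\varphi\in C_c^\infty$,
\[
\|Q\|_{\dot H^s}^2\le\|Q\|_{H^1}^2\le\Big(\frac{\|\varphi\|_{H^1}}{\|\varphi\|_{L^{p+1}}}\Big)^{\frac{2(p+1)}{p-1}}\longrightarrow\Big(\frac{\|\varphi\|_{H^1}}{\|\varphi\|_{L^6}}\Big)^3.
\]
For concentrated truncations of $W$, the last number is arbitrarily close to $\|\nabla W\|_{L^2}^2$.
\end{proof}

\section{Applications}\label{appB}

In (1) and (2) below, $p_\delta<p<5$.

\smallskip
\noindent(1) \underline{Classification by the critical norm.} Let $u$ be any radial $H^1$ solution, with maximal forward time $T_+$, such that
\[
\limsup_{t\to T_+}\|u(t)\|_{\dot H^s}^2\le(2-\delta)\|Q\|_{\dot H^s}^2.
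\]
Then $T_+=\infty$, $u$ is bounded in $H^1$, and the conclusion of Theorem \ref{main} holds. In particular, $u$ scatters if $\limsup_{t\to T_+}\|u(t)\|_{\dot H^s}<\|Q\|_{\dot H^s}$. The solution $e^{it}Q$ shows that this criterion is sharp.

Boundedness follows from the argument of Merle and Rapha\"el \cite[Section 1.2]{MR08}. If it fails, choose $t_n$ with $\|\nabla u(t_n)\|_{L^2}=\max_{[0,t_n]}\|\nabla u\|_{L^2}\to\infty$, and rescale so that this norm is $1$. The radial embedding $\dot H^s\cap\dot H^1\subset L^{p+1}$ is compact. So the weak limit is a nonzero radial solution in $\dot H^s\cap\dot H^1$ which has $E\le0$ and exists for all negative times. But \cite[Theorem 1]{MR08} states that nonzero radial data in $\dot H^s\cap\dot H^1$ with $E\le0$ blow up in finite time. Finally, \eqref{hyp} holds because $\|u(t)\|_{\dot H^s}^2=\|u(t)-e^{it\Delta}u_+\|_{\dot H^s}^2+\|u_+\|_{\dot H^s}^2+o(1)$.

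\smallskip
\noindent(2) \underline{Nonexistence of breathers.} A radial global solution whose orbit is precompact in $H^1$ is non-radiative. So the ground states are the only nonzero radial solutions that are periodic, quasi-periodic, or almost periodic in $H^1$ and obey the bound in Theorem \ref{liouville}.

\smallskip
\noindent(3) \underline{Optimality of the number $2$.} Proposition \ref{profile} applies to $u_n=e^{it}Q$ with $p_n\to5$. It shows that a rescaling of $Q$ converges to $W$. Together with Lemma \ref{Qsize}, this gives $\|Q\|_{\dot H^s}\to\|\nabla W\|_{L^2}$ as $p\to5$.

By Nehari's method \cite{BW93}, there is a sign-changing radial solution $Q^*$ of $-\Delta\varphi+\varphi=|\varphi|^{p-1}\varphi$. It minimizes the $H^1$ norm among the sums $\varphi_1-\varphi_2$ of nonnegative radial functions on the Nehari manifold, supported in a ball and in its complement respectively. Take two truncations of $W$ at widely separated small scales and with disjoint supports. As in Lemma \ref{Qsize}, we get $\limsup_{p\to5}\|Q^*\|_{\dot H^s}^2\le2\|\nabla W\|_{L^2}^2$. Hence $e^{it}Q^*$ satisfies \eqref{hyp} with $2+\delta$ in place of $2-\delta$ when $p$ is close to $5$. It satisfies neither alternative of Theorem \ref{main}.

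\end{document}
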